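\documentclass[10pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb,mathtools}
\usepackage[a4paper,margin=1in]{geometry}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\E}{\mathbf{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\T}{\mathrm{T}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{condition}{Condition}

\title{The area law for lattice $\phi^4$ theory and decay-convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The area law asserts that, in a gapped ground state, the entanglement entropy of a region is at most proportional to the size of its boundary. For interacting bosons it has been derived from a gap only in one dimension. We prove it for the ferromagnetic lattice $\phi^4$ Hamiltonian, double wells included, in every dimension and on every graph: if the gap is $\Delta$, the R\'enyi entropy of order $1/2$ is at most the total coupling across the boundary divided by $2\Delta^2$. The constant is optimal. The proof bounds entanglement by the memory of a hidden Markov model. That memory is controlled, uniformly in the data and the state dimension, by a correlation inequality. The results extend to the transverse-field Ising model, to the quantum critical point in dimension three or more, and, by the decay-convexity method of Whiteley, Jones and Domanski, to weakly frustrated couplings and to all summable power laws in dimension two or more.
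\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\Lambda$ be a finite set of \emph{sites}, and let the \emph{couplings} $J=(J_{ij})_{i,j\in\Lambda}$ form a symmetric matrix with nonnegative entries and zero diagonal. With $g_i>0$ and $a_i\in\mathbb{R}$, the lattice $\phi^4$ Hamiltonian on $L^2(\mathbb{R}^\Lambda)$ is
\begin{equation}\label{eq:H0}
H_0\coloneqq-\frac12\sum_{i\in\Lambda}\frac{\partial^2}{\partial x_i^2}+V_0,\qquad
V_0(x)\coloneqq\sum_{i\in\Lambda}(g_ix_i^4+a_ix_i^2)-\frac12\sum_{i,j\in\Lambda}J_{ij}x_ix_j .
\end{equation}
It is the basic interacting model of lattice field theory and of structural transitions in crystals. Its spectrum is discrete, and its lowest eigenvalue is simple, with a positive normalized eigenfunction called the \emph{ground state}. The distance to the next eigenvalue is the \emph{gap}. Given $A\subset\Lambda$, regard the ground state as an integral kernel in the variables $(x_A,x_{\Lambda\setminus A})$, with singular values $s_1\geq s_2\geq\cdots$. The \emph{entanglement entropy} of $A$ and its R\'enyi version of order $1/2$ are
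\begin{equation}\label{eq:entropies}
S(A)\coloneqq-\sum_l s_l^2\log s_l^2,\qquad S_{1/2}(A)\coloneqq2\log\sum_l s_l ,
\end{equation}
and $S(A)\leq S_{1/2}(A)$. For nearest-neighbour couplings on $\Lambda\subset\mathbb{Z}^D$, the \emph{area law} is the conjecture that a lower bound on the gap implies $S(A)\leq C|\partial A|$, where $\partial A$ is the set of edges joining $A$ to $\Lambda\setminus A$ and $C$ does not depend on $A$ or $\Lambda$. See \cite{ecp} for a survey.

Most work on this conjecture concerns bounded interactions and finitely many states per site. There it was proved for $D=1$ by Hastings \cite{hastings}, and a proof for $D=2$ appears in the recent preprint \cite{openai}. In any dimension the area law is preserved along gapped paths of Hamiltonians \cite{vmv}, and Aizenman and Warzel \cite{aw} obtained an area-type bound throughout the subcritical phase of the transverse-field Ising model. Much less is known for bosons. Gapped harmonic lattices obey the area law \cite{cepd}, and a hypothesis on the specific heat gives it up to a logarithm \cite{bc}. The closest work to ours is that of Kim and Kuwahara \cite{kk}, who proved it for gapped $\phi^4$ chains. They left $D\geq2$ open, even under the additional assumption of a gapped path to a non-interacting model.

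We settle this problem for \eqref{eq:H0}. If the gap is at least $\Delta$, then for every $A\subset\Lambda$,
\begin{equation}\label{eq:headline}
S(A)\leq S_{1/2}(A)\leq\frac{1}{2\Delta^2}\sum_{i\in A,\,j\notin A}J_{ij}.
\end{equation}

Our argument has a parallel in the work of Whiteley, Jones and Domanski \cite{wjd} on path estimation in hidden Markov models (HMMs). They show that an estimate of the present state forgets remote observations if the gradient of the negative log-posterior is strongly monotone in an inner product with geometric weights in time, a property they call \emph{decay-convexity}. The rate of forgetting is the same for all data, whether or not these come from the model, and need not depend on the dimension of the state. Both features are needed here. We view the imaginary-time path of the whole lattice as a hidden signal, of dimension $|\Lambda|$, and observe it in a way which cancels the couplings between $A$ and its complement. An interpolation identity then bounds $S_{1/2}(A)$ by the covariance between the past and future of the signal, given data which are symmetric under time reversal and so are far from typical. For ferromagnetic couplings this covariance is controlled by an inequality of Ding, Song and Sun \cite{dss}. Decay-convexity carries the estimate to couplings of either sign. We apply it to an auxiliary field, whose potential is decay-convex although $V_0$ need not be convex.

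The method gives more than the conjecture asks for. Firstly, \eqref{eq:headline} holds on arbitrary graphs and for an entropy of order below one. For general gapped Hamiltonians the area law can fail on arbitrary graphs \cite{ahl}, and so can R\'enyi area laws of order below one \cite{kuwahara}. Secondly, it tolerates frustrated perturbations, and for $D\geq2$ it gives an area law for couplings bounded by any summable power of the distance, even when the right hand side of \eqref{eq:headline} grows faster than the area. Thirdly, for $D\geq3$ it gives a bound which does not deteriorate as the gap closes. On $\mathbb{Z}^3$ we obtain $S_{1/2}(A)\leq0.17\,|\partial A|$ up to and including the critical coupling. All of these statements also hold for the transverse-field Ising model. We know of no earlier proof of an area law at the critical point of either model.

There are limits to what we prove. The ordered phase, strong frustration and R\'enyi orders below $1/2$ are not treated. For $D=2$ our constant grows logarithmically as the gap closes, so the area law at the two-dimensional critical point is not obtained.

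Section \ref{sec:defns} sets up the models and the HMM. Section \ref{sec:bounds} states the bound on entanglement in terms of memory, followed by Theorems \ref{thm:gap} and \ref{thm:chi}. Section \ref{sec:discussion} deduces \eqref{eq:headline} and the results on long-range couplings and critical points. Proofs are collected in the appendices.

\section{Definitions}\label{sec:defns}

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for Euclidean or $L^2$ inner products and norms. For a matrix, $\|\cdot\|$ is the operator norm. For a matrix or kernel, $\|\cdot\|_{\tr}$ is the sum of the singular values. Two cases are treated together.
\begin{itemize}
\item \emph{Oscillators}: $\mathbb{X}=\mathbb{R}$ with Lebesgue measure, and $H_{\rm kin}=-\frac12\sum_i\partial^2/\partial x_i^2$.
\item \emph{Spins}: $\mathbb{X}=\{-1,1\}$ with counting measure, and $H_{\rm kin}=-\sum_i\Gamma_i\sigma_i$, where $\sigma_i$ flips the sign of $x_i$ and $0<\Gamma_i\leq1/4$. The upper bound only fixes the unit of energy.
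\end{itemize}
On $L^2(\mathbb{X}^\Lambda)$ let $H_0=H_{\rm kin}+V_0$, with $V_0$ as in \eqref{eq:H0}. For spins this is the transverse-field Ising model, up to an additive constant. With $\psi_0$ and $E_0$ the ground state and its energy, define the matrices
\[
G_{ij}(t)\coloneqq\big\langle x_i\psi_0,\,e^{-|t|(H_0-E_0)}x_j\psi_0\big\rangle,\qquad \chi\coloneqq\int_{\mathbb{R}}G(t)\,\dd t .
\]
For a real symmetric matrix $K$ and a vector $h\in\mathbb{R}^\Lambda$, both without sign restrictions, let
\[
H\coloneqq H_{\rm kin}+V,\qquad V(x)\coloneqq V_0(x)-\tfrac12\langle x,Kx\rangle-\langle h,x\rangle .
\]
From now on the entropies \eqref{eq:entropies} refer to the ground state $\psi$ of $H$, so that $S_{1/2}(A)=2\log\|\psi\|_{\tr}$, whereas $G$ and $\chi$ always refer to $H_0$. Put $J(A)\coloneqq\sum_{i\in A,j\notin A}J_{ij}$, and let $K_A$ be the block $(K_{ij})_{i\in A,j\notin A}$.

We say that a matrix $M:\mathbb{R}^\Lambda\to\mathbb{R}^r$ \emph{separates} $A$ if
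\[
(M^\T M)_{ij}=J_{ij}+K_{ij}\qquad\text{for all }i\in A,\ j\notin A .
\]
In that case $V(x)+\frac12\|Mx\|^2$ is a function of $x_A$ plus a function of $x_{\Lambda\setminus A}$.

For $T>0$ and $N\geq1$ let $\tau\coloneqq T/(N+1)$, and let $q$ be the kernel of $e^{-\tau H_{\rm kin}}$. In both cases
\begin{equation}\label{eq:q}
q(x,x')\propto\exp\sum_i\big\{\beta_ix_ix_i'-b(x_i^2+x_i'^2)\big\},\qquad\beta_i>0,\ b\geq0,
\end{equation}
and this formula defines $q(x,0)$ for spins too. For $\theta\in[0,1]$ and $y=(y_1,\ldots,y_N)\in(\mathbb{R}^r)^N$ put
\[
w_n(x)\coloneqq\exp\Big\{-\tau V(x)+\langle y_{|n|},Mx\rangle-\frac{\theta\tau}{2}\|Mx\|^2\Big\},\qquad n\in I\coloneqq\{\pm1,\ldots,\pm N\}.
\]
For $\theta>0$, the last two terms are the log-likelihood of an observation $y_{|n|}\sim\mathcal{N}(\theta\tau Mx,\theta\tau\,\mathrm{Id})$, up to a term free of $x$. With $\phi_n\in\mathbb{X}^\Lambda$ and the convention $\phi_{\pm(N+1)}=0$, define
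\begin{align}
\psi_{\theta,y}(\phi_0)&\coloneqq\int\prod_{n=0}^Nq(\phi_n,\phi_{n+1})\prod_{n=1}^Nw_n(\phi_n)\,\dd\phi_1\cdots\dd\phi_N,\label{eq:filter}\\
\pi_{\theta,y}(\dd\phi)&\coloneqq\frac{1}{\|\psi_{\theta,y}\|^2}\prod_{n=-N-1}^Nq(\phi_n,\phi_{n+1})\prod_{n\in I}w_n(\phi_n)\,\dd\phi_{-N}\cdots\dd\phi_N.\label{eq:posterior}
\end{align}
The probability measure $\pi_{\theta,y}$ is the posterior of the signal given time-symmetric data. Its worst-case \emph{memory} is
\[
\mathcal{M}_{T,N}(M)\coloneqq\sup_{\theta,y}\ \tau\sum_{n=1}^N\tr\big\{M\Cov_{\pi_{\theta,y}}(\phi_n,\phi_{-n})M^\T\big\}.
\]

Finally, for $\gamma>0$ and $z,z'\in(\mathbb{R}^\Lambda)^I$, let $\langle z,z'\rangle_\gamma\coloneqq\sum_{n\in I}\gamma^n\langle z_n,z_n'\rangle$, with norm $\|\cdot\|_\gamma$. Following \cite{wjd}, a function $U$ is called \emph{$(\gamma,\lambda)$-decay-convex} if $\lambda>0$ and its Euclidean gradient satisfies
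\begin{equation}\label{eq:dc}
\langle z-z',\nabla U(z)-\nabla U(z')\rangle_\gamma\geq\lambda\|z-z'\|_\gamma^2\qquad\text{for all }z,z'.
\end{equation}

\section{Quantitative bounds for entanglement entropies}\label{sec:bounds}

Both theorems of this section rest on the following link between entanglement and forgetting.

\begin{proposition}\label{prop:memory}
If $M$ separates $A$, then
\[
S_{1/2}(A)\leq\sup_{T>0}\,\limsup_{N\to\infty}\,\mathcal{M}_{T,N}(M).
\]
\end{proposition}

\begin{condition}\label{cond:decay}
There is $\Delta>0$ such that $\|G(t)\|\leq e^{-\Delta|t|}/(2\Delta)$ for all $t\in\mathbb{R}$.
\end{condition}

\begin{theorem}\label{thm:gap}
Suppose that Condition \ref{cond:decay} holds and that $\|K\|\leq\Delta^2/8$. Then for every $h\in\mathbb{R}^\Lambda$ and every $A\subset\Lambda$,
\begin{equation}\label{eq:gap_bound}
S_{1/2}(A)\leq\Big(1+\frac{16\|K\|}{\Delta^2}\Big)\frac{J(A)+\|K_A\|_{\tr}}{2\Delta^2}.
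\end{equation}
\end{theorem}

\noindent Appendix \ref{app:main} contains the proofs. Some comments may help in reading \eqref{eq:gap_bound}.
\begin{itemize}
\item The parameters $g_i$ and $a_i$, and the geometry of the couplings away from the boundary of $A$, enter only through $\Delta$.
\item The constant $1/2$ cannot be lowered. Take two sites with coupling $J_{12}$, and $K=0$, $h=0$. For spins with $\Gamma_i=1/4$, one has $S_{1/2}=\log(1+J_{12}/R)$ and the gap is $R-J_{12}$, where $R^2=1/4+J_{12}^2$. For oscillators with $a_i=1/2$, in the harmonic limit $g_i\to0$, one has $S_{1/2}=\frac14\log\frac{1+J_{12}}{1-J_{12}}$ and the squared gap is $1-J_{12}$. In both cases the ratio of $S_{1/2}$ to its bound tends to $1$ as $J_{12}\to0$.
\item The perturbation is charged through the trace norm of $K_A$, which can be far smaller than $\sum_{i\in A,j\notin A}|K_{ij}|$. This part of the theorem is where decay-convexity is used. When $K=0$ the auxiliary field is absent and correlation inequalities suffice.
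\item Since $\sum_{l>m}s_l^2\leq e^{S_{1/2}(A)}/m$, the ground state is within $\epsilon$ in norm of a sum of $\lceil e^{S_{1/2}(A)}\epsilon^{-2}\rceil$ product vectors.
\end{itemize}

For purely ferromagnetic couplings, Condition \ref{cond:decay} can be dropped in favour of a local quantity.

\begin{theorem}\label{thm:chi}
If $K=0$, then for every $h\in\mathbb{R}^\Lambda$ and every $A\subset\Lambda$,
\[
S_{1/2}(A)\leq\frac14\sum_{i\in A,\,j\notin A}J_{ij}\,(\chi_{ii}+2\chi_{ij}+\chi_{jj}).
\]
\end{theorem}

\noindent This is also proved in appendix \ref{app:main}. It is useful near a phase transition, where individual entries of $\chi$ can stay bounded while $\|\chi\|$ diverges.

\section{Discussion}\label{sec:discussion}

\subsection{A guide to using Theorems \ref{thm:gap} and \ref{thm:chi}}

To use Theorem \ref{thm:gap}, one divides the couplings of a given model into a ferromagnetic part $J$ and a remainder $K$, and checks Condition \ref{cond:decay} for the former. Section \ref{sec:verify} does the checking, and section \ref{sec:longrange} shows that a nonzero remainder can be the right choice even for a ferromagnet. Theorem \ref{thm:chi} needs only estimates on entries of $\chi$, which section \ref{sec:critical} takes from the infrared bound. Everything below holds for both oscillators and spins, and the proofs are in appendix \ref{app:discussion}.

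\subsection{Verifying Condition \ref{cond:decay}}\label{sec:verify}

\begin{lemma}\label{lem:verify}
a) If the gap of $H_0$ is at least $\Delta$, then Condition \ref{cond:decay} holds with that $\Delta$.

\noindent b) If Condition \ref{cond:decay} holds, it continues to hold with the same $\Delta$ when $J$ is replaced by any symmetric $J'$ with $0\leq J'_{ij}\leq J_{ij}$.
\end{lemma}

Part a) and Theorem \ref{thm:gap} give the area law announced in section \ref{sec:intro}.

\begin{corollary}\label{cor:area}
If $K=0$ and the gap of $H_0$ is at least $\Delta$, then \eqref{eq:headline} holds for every $h$ and every $A\subset\Lambda$.
\end{corollary}

\subsection{An example with long-range couplings}\label{sec:longrange}

If $J_{ij}$ is of order $\|i-j\|^{-\alpha}$ on $\mathbb{Z}^D$ with $D<\alpha<D+1$, then for a cube $A$ of side $\ell$ in a large system, $J(A)$ is of order $\ell^{2D-\alpha}$. This exceeds the area $\ell^{D-1}$. Moving the distant couplings into $K$ removes the excess.

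\begin{corollary}\label{cor:longrange}
Let $\Lambda\subset\mathbb{Z}^D$ and $0\leq J_{ij}\leq\kappa\|i-j\|^{-\alpha}$, with $\alpha>\max\{D,1+D/2\}$. Suppose that $K=0$ and the gap of $H_0$ is at least $\Delta$. If $A$ is the intersection of $\Lambda$ with a cube of side $\ell$, then for every $h$,
\[
S_{1/2}(A)\leq C\ell^{D-1},
\]
where $C$ depends only on $D$, $\alpha$ and $\kappa/\Delta^2$.
\end{corollary}

For $D\geq2$ the hypothesis on $\alpha$ is just summability. No regularity or translation invariance of $J$ is required.

\subsection{Application to the quantum critical point}\label{sec:critical}

Let $g_i$, $a_i$ and $\Gamma_i$ be independent of $i$, and let $J_{ij}$ equal $\kappa>0$ for nearest neighbours and zero otherwise. Write $\Delta_L(\kappa)$ for the gap of $H_0$ on the torus $(\mathbb{Z}/L\mathbb{Z})^D$, with $L$ even. We define the critical coupling as the edge of the gapped phase,
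\[
\kappa_c\coloneqq\sup\big\{\kappa:\ \limsup_{L\to\infty}\Delta_L(\kappa)>0\big\}.
\]
Put $\varepsilon(p)\coloneqq\sum_{m=1}^D(1-\cos p_m)$ and $I_D\coloneqq(2\pi)^{-D}\int_{[-\pi,\pi]^D}\varepsilon(p)^{-1}\dd p$, which is finite for $D\geq3$.

\begin{corollary}\label{cor:critical}
Let $D\geq3$, $K=0$ and $0<\kappa\leq\kappa_c$. Then for every finite $\Lambda\subset\mathbb{Z}^D$, every $h$ and every $A\subset\Lambda$,
\[
S_{1/2}(A)\leq\Big(\frac{I_D}{2}-\frac{1}{4D}\Big)|\partial A| .
\]
\end{corollary}

The constant involves no parameter of the model other than $D$. Watson's value $I_3=0.5054\ldots$ makes it smaller than $0.17$ for $D=3$. For $D=2$ the same proof gives $S_{1/2}(A)\leq C\log(2+\kappa/\Delta^2)\,|\partial A|$ with $C$ absolute, whenever $\limsup_L\Delta_L(\kappa)>\Delta>0$.

\subsection{Comparison to the assumptions of \cite{kk} and \cite{openai}}

The results of \cite{kk} allow general even polynomial interactions, and also models of Bose--Hubbard type, so their class of Hamiltonians is wider than ours. They concern the von Neumann entropy for $D=1$, with couplings decaying faster than the inverse square of the distance. The standard $\phi^4$ model of \cite{kk} has a uniform nearest-neighbour coupling of either sign. On $\mathbb{Z}^D$ it is reduced to \eqref{eq:H0} by rescaling the energy and, if necessary, changing the sign of $x_i$ on one sublattice. Neither operation affects the entropies, so Corollary \ref{cor:area} covers that model in every dimension.

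The theorem of \cite{openai} makes no assumption on signs, but requires $D=2$, finite range, bounded interactions and finite local dimension. It therefore does not apply to \eqref{eq:H0}. For spins, where \cite{vmv,aw,openai} bear on the von Neumann entropy in the gapped phase, our contributions are the order $1/2$, the optimal constant on arbitrary graphs, and Corollaries \ref{cor:longrange} and \ref{cor:critical}.

\appendix

\section{Covariance estimates}

\subsection{Covariances under decay-convexity}

The next lemma combines the contraction argument of \cite{wjd} with the semigroup formula for a covariance. Weighted covariance estimates of this type go back to Helffer and Sj\"ostrand \cite{hs}.

\begin{lemma}\label{lem:cov}
Let $U$ be smooth and $(\gamma,\lambda)$-decay-convex, with bounded Hessian, and let $\mu(\dd z)\propto e^{-U(z)}\dd z$. For smooth $F,\tilde F$ with bounded gradients,
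\[
|\Cov_\mu(F,\tilde F)|\leq\frac1\lambda\,\sup_z\|\nabla F(z)\|_\gamma\,\sup_z\|\nabla\tilde F(z)\|_{1/\gamma}.
\]
\end{lemma}

\begin{proof}
Applying \eqref{eq:dc} infinitesimally along an eigenvector of $\nabla^2U(z)$ shows that every eigenvalue is at least $\lambda$. Thus $\mu$ is well defined and strongly log-concave. Let $P_t$ be the semigroup of the $\mu$-reversible diffusion $\dd Z_t=-\nabla U(Z_t)\dd t+\sqrt2\,\dd B_t$. For two solutions driven by the same Brownian motion, \eqref{eq:dc} gives
\[
\frac{\dd}{\dd t}\|Z_t-Z_t'\|_\gamma^2\leq-2\lambda\|Z_t-Z_t'\|_\gamma^2 .
\]
Hence $P_t$ reduces Lipschitz constants with respect to $\|\cdot\|_\gamma$ by a factor $e^{-\lambda t}$. The norm dual to $\|\cdot\|_\gamma$ under the Euclidean pairing is $\|\cdot\|_{1/\gamma}$, so $\|\nabla P_t\tilde F\|_{1/\gamma}\leq e^{-\lambda t}\sup\|\nabla\tilde F\|_{1/\gamma}$. Insert this in
\[
\Cov_\mu(F,\tilde F)=\int_0^\infty\!\!\int\langle\nabla F,\nabla P_t\tilde F\rangle\,\dd\mu\,\dd t .\qedhere
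\]
\end{proof}

\subsection{Covariances of ferromagnetic path measures}

Consider finitely many $\mathbb{X}$-valued variables with joint density proportional to
\begin{equation}\label{eq:ferro}
\exp\Big\{\sum_{u<v}\beta_{uv}x_ux_v-\sum_u(g_ux_u^4+a_ux_u^2)+\sum_uh_ux_u\Big\},\qquad\beta_{uv}\geq0,\ g_u\geq0,
\end{equation}
and assume that this density is dominated by a multiple of a Gaussian density. We use two known facts.
\begin{itemize}
\item[(i)] For all real $h$ and all $u,v$, \ $0\leq\Cov_h(x_u,x_v)\leq\E_{h=0}[x_ux_v]$.
\item[(ii)] $\E_{h=0}[x_ux_v]$ is nondecreasing in each coupling $\beta$ and nonincreasing in each coefficient $a$.
\end{itemize}
Fact (ii) is the second Griffiths inequality, and the lower bound in (i) is the FKG inequality; see \cite{simon}. The upper bound in (i) is \cite[Cor.~1.3]{dss} for spins. It passes to oscillators by the construction of \cite{sg}, as stated in \cite[Sec.~2]{bd} for constant $g_u>0$ and an arbitrary ferromagnetic quadratic form. Rescaling each $x_u$ gives the case of unequal $g_u>0$, and dominated convergence allows $g_u=0$.

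\begin{lemma}\label{lem:domination}
For each $T>0$ there is a sequence $\delta_N\to0$, depending only on $H_0$ and $T$, with the following property. Let $W$ be obtained from $V_0$ by decreasing any of the $J_{ij}$, keeping them nonnegative, and increasing any of the $a_i$. For arbitrary vectors $f_n\in\mathbb{R}^\Lambda$, let $C_{mn}$ be the matrix $\Cov(\phi_m,\phi_n)$ under the density proportional to
\begin{equation}\label{eq:ferropath}
\prod_{n=-N-1}^Nq(\phi_n,\phi_{n+1})\prod_{n\in I}\exp\{-\tau W(\phi_n)+\langle f_n,\phi_n\rangle\}.
\end{equation}
Then $0\leq(C_{mn})_{ij}\leq G_{ij}((m-n)\tau)+\delta_N$ for all $|m|,|n|\leq N$ and $i,j\in\Lambda$. Moreover, the entries of $G(t)$ are nonnegative and nondecreasing in $J$.
\end{lemma}

\begin{proof}
By \eqref{eq:q}, the density \eqref{eq:ferropath} has the form \eqref{eq:ferro}. Facts (i) and (ii) give $0\leq C_{mn}\leq G^{T,N}_{mn}$ entrywise, where $G^{T,N}_{mn}$ denotes $\E[\phi_m\phi_n^\T]$ in the case $W=V_0$, $f=0$.

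Let $\omega$ be a Brownian bridge from $0$ to $0$ on $[-T,T]$ for oscillators. For spins, let it be the stationary process whose $i$th coordinate flips at rate $\Gamma_i$. When $W=V_0$ and $f=0$, \eqref{eq:ferropath} is the law of $(\omega(n\tau))_n$ reweighted by $\exp\{-\tau\sum_{n\in I}V_0(\omega(n\tau))\}$. These weights are bounded uniformly in $N$ and converge almost surely to $\exp\{-\int_{-T}^TV_0(\omega(t))\dd t\}$. Let $G^T(s,t)$ be the two-point function of $\omega$ under the limiting weight. Since $\sup_t\|\omega(t)\|^2$ is integrable, dominated convergence gives
\[
\delta_N\coloneqq\max_{m,n,i,j}\big|(G^{T,N}_{mn})_{ij}-G^T_{ij}(m\tau,n\tau)\big|\to0 .
\]

It remains to compare $G^T$ with $G$. Take an integer $k\geq2$ and keep $\tau$ fixed. The measure with horizon $T$ arises from the one with horizon $kT$ by deleting the couplings $\beta_i$ between times $N$ and $N+1$, and between times $-N$ and $-N-1$. By (ii), and letting $N\to\infty$, we get $G^T(s,t)\leq G^{kT}(s,t)$ entrywise. The Feynman--Kac formula \cite{simon} and the spectral theorem give $G^{kT}(s,t)\to G(s-t)$ as $k\to\infty$. This proves the upper bound. Nonnegativity and monotonicity in $J$ hold for $G^{T,N}$ by (i) and (ii), and they survive both limits.
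\end{proof}

\section{Proofs for section \ref{sec:bounds}}\label{app:main}

The first proof uses a Hubbard--Stratonovich decoupling, followed by Gaussian interpolation of a fractional moment of a partition function. The latter is a technique of Guerra \cite{guerra} from the theory of spin glasses.

\begin{proof}[Proof of Proposition \ref{prop:memory}]
Fix $T$ and $N$. With $Y_\theta\sim\mathcal{N}(0,\theta\tau\,\mathrm{Id})$ on $(\mathbb{R}^r)^N$, define
\[
Z(\theta,y)\coloneqq\|\psi_{\theta,y}\|^2,\qquad f\coloneqq Z^{1/2},\qquad\Phi(\theta)\coloneqq\E f(\theta,Y_\theta).
\]

\emph{Step 1: the endpoints.} Clearly $\Phi(0)=\|\psi_{0,0}\|$. The kernel $q$ is a product over sites and $M$ separates $A$. Hence, for $\theta=1$, the integrand in \eqref{eq:filter} factorizes between $A$ and its complement. So $\psi_{1,y}$ has rank one and $\|\psi_{1,y}\|_{\tr}=\|\psi_{1,y}\|$. The Gaussian moment generating function gives $\E\psi_{1,Y_1}=\psi_{0,0}$, and by the triangle inequality
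\begin{equation}\label{eq:endpoint}
\|\psi_{0,0}\|_{\tr}\leq\Phi(1).
\end{equation}

\emph{Step 2: the derivative.} For oscillators, each $\phi_n$ with $n\in I$ carries a confining quartic term. Therefore $Z$ and its derivatives of order at most two are bounded by $C\exp(C\|y\|^{4/3})$, while Jensen's inequality gives $Z\geq C^{-1}\exp(-C\|y\|)$. Here $C$ does not depend on $\theta\in[0,1]$ or $y$. The same bounds are immediate for spins. Thus $\Phi$ is continuous on $[0,1]$, and on $(0,1)$ Gaussian integration by parts gives
\[
\Phi'(\theta)=\E\Big[\Big(\partial_\theta f+\frac\tau2\tr\nabla_y^2f\Big)(\theta,Y_\theta)\Big].
\]
Write $u_n=M\phi_n$, and $\E_\pi$ for expectation under $\pi_{\theta,y}$. From \eqref{eq:posterior},
\begin{align*}
\partial_\theta\log Z&=-\frac\tau2\sum_{n=1}^N\E_\pi\big[\|u_n\|^2+\|u_{-n}\|^2\big],\\
\nabla_{y_n}\log Z&=\E_\pi[u_n+u_{-n}],\\
\tr\nabla^2_{y_n}\log Z&=\E_\pi\|u_n+u_{-n}\|^2-\|\E_\pi[u_n+u_{-n}]\|^2 .
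\end{align*}
Also $f^{-1}\partial_\theta f=\frac12\partial_\theta\log Z$ and $f^{-1}\tr\nabla^2_yf=\frac12\tr\nabla^2_y\log Z+\frac14\|\nabla_y\log Z\|^2$. Combining these,
\[
\frac1f\Big(\partial_\theta f+\frac\tau2\tr\nabla_y^2f\Big)
=\frac\tau2\sum_{n=1}^N\Big\{\E_\pi\langle u_n,u_{-n}\rangle-\frac14\|\E_\pi[u_n+u_{-n}]\|^2\Big\}.
\]
The measure $\pi_{\theta,y}$ is invariant under $n\mapsto-n$, so $\E_\pi u_n=\E_\pi u_{-n}$. The expression in braces is therefore exactly $\tr\Cov_\pi(u_n,u_{-n})$. It follows that $\Phi'\leq\frac12\mathcal{M}_{T,N}(M)\,\Phi$. Integrating and using \eqref{eq:endpoint},
\begin{equation}\label{eq:discrete}
2\log\frac{\|\psi_{0,0}\|_{\tr}}{\|\psi_{0,0}\|}\leq\mathcal{M}_{T,N}(M).
\end{equation}

\emph{Step 3: the limit.} For oscillators, the Feynman--Kac formula shows that $\psi_{0,0}(x)$ converges, as $N\to\infty$, to the kernel $e^{-TH}(x,0)$. Since $V$ is bounded below, the sequence is dominated by a multiple of the free heat kernel at time $T$, and so it converges in $L^2$. For spins, the Lie product formula shows that a multiple of $\psi_{0,0}$ converges to $e^{-TH}1$. In either case the limit is a positive vector which evolves under $e^{-TH}$, so after normalization it converges in $L^2$ to $\psi$ as $T\to\infty$. The trace norm is lower semicontinuous on $L^2$, being the supremum of pairings with finite-rank kernels of operator norm at most one. Passing to the two limits in \eqref{eq:discrete} finishes the proof.
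\end{proof}

The device of working with an auxiliary Gaussian field whose potential is convex, when the original potential is not, is taken from Bauerschmidt and Bodineau \cite{bb}.

\begin{proof}[Proof of Theorem \ref{thm:gap}]
\emph{Step 1: a separating matrix.} Take a singular value decomposition $K_A=\sum_l\rho_l\xi_l\eta_l^\T$, and extend the orthonormal vectors $\xi_l\in\mathbb{R}^A$ and $\eta_l\in\mathbb{R}^{\Lambda\setminus A}$ by zero to $\Lambda$. With $e_i$ the coordinate vectors, let $M$ have the rows
\[
\sqrt{J_{ij}}\,(e_i+e_j)^\T\quad(i\in A,\ j\notin A)\qquad\text{and}\qquad\sqrt{\rho_l}\,(\xi_l+\eta_l)^\T .
\]
Write $M^\T M=P+Q$ for the contributions of the two families. For $i\in A$ and $j\notin A$ we have $P_{ij}=J_{ij}$ and $Q_{ij}=K_{ij}$, so $M$ separates $A$. Furthermore
\begin{equation}\label{eq:trM}
\tr M^\T M=2\{J(A)+\|K_A\|_{\tr}\},\qquad 0\preceq Q\preceq2\|K\|\,\mathrm{Id}.
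\end{equation}
Put $k\coloneqq4\|K\|\leq\Delta^2/2$. For fixed $\theta$ and $y$ we can write
\[
V(x)+\frac\theta2\|Mx\|^2=W(x)-\frac12\langle x,Bx\rangle-\langle h,x\rangle,
\]
where
\[
W(x)\coloneqq V_0(x)+\frac\theta2\langle x,Px\rangle+\frac32\|K\|\,\|x\|^2,\qquad B\coloneqq K-\theta Q+3\|K\|\,\mathrm{Id}.
\]
By \eqref{eq:trM}, $0\preceq B\preceq k\,\mathrm{Id}$. The function $W$ arises from $V_0$ by multiplying the couplings across the boundary of $A$ by $1-\theta$ and increasing the $a_i$, so it is admissible in Lemma \ref{lem:domination}.

\emph{Step 2: the auxiliary field.} Given $\phi\sim\pi_{\theta,y}$, draw $z_n\sim\mathcal{N}(\sqrt\tau B^{1/2}\phi_n,\mathrm{Id})$ independently for $n\in I$. In the joint density the terms $\tau\langle\phi_n,B\phi_n\rangle/2$ cancel. Hence the law of $\phi$ given $z$ is \eqref{eq:ferropath} with
\[
f_n=\tau h+M^\T y_{|n|}+\sqrt\tau B^{1/2}z_n .
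\]
Let $C_{mn}(z)$ be its covariance blocks. On matrices with nonnegative entries, the operator norm is monotone in the entries. Lemma \ref{lem:domination} and Condition \ref{cond:decay} therefore give
\begin{equation}\label{eq:cl}
\|C_{mn}(z)\|\leq c_{m-n},\qquad c_l\coloneqq(1+\epsilon_N)\frac{e^{-\Delta\tau|l|}}{2\Delta},
\end{equation}
where $\epsilon_N\coloneqq2\Delta e^{2\Delta T}|\Lambda|\delta_N\to0$. This bound does not depend on $\theta$, $y$ or $z$.

\emph{Step 3: decay-convexity.} The marginal density of $z$ is proportional to $e^{-U}$, where $U(z)$ is $\frac12\sum_n\|z_n\|^2$ minus the logarithm of the integral of \eqref{eq:ferropath}. The Hessian of $U$ has blocks
\[
\mathbf{1}_{m=n}\,\mathrm{Id}-\tau B^{1/2}C_{mn}(z)B^{1/2},
\]
and in particular it is bounded. Choose $\gamma\coloneqq e^{-\Delta\tau}$. For $v\in(\mathbb{R}^\Lambda)^I$ put $\bar v_n=\gamma^{n/2}\|v_n\|$. By \eqref{eq:cl} and Young's convolution inequality,
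\[
\langle v,\nabla^2U(z)v\rangle_\gamma\geq\|v\|_\gamma^2-k\tau\sum_{m,n\in I}\gamma^{(m-n)/2}c_{m-n}\bar v_m\bar v_n\geq\lambda_N\|v\|_\gamma^2,
\]
where $\lambda_N\coloneqq1-k\tau\sum_{l\in\mathbb{Z}}\gamma^{l/2}c_l$. Summing geometric series gives, as $N\to\infty$,
\begin{equation}\label{eq:limits}
\tau\sum_{l\in\mathbb{Z}}\gamma^{l/2}c_l\to\frac{4}{3\Delta^2},\quad
\tau\sum_{l\in\mathbb{Z}}\gamma^lc_l^2\to\frac1{3\Delta^3},\quad
\tau\sum_{n\geq1}c_{2n}\to\frac1{4\Delta^2},\quad
\tau\sum_{n\geq1}\gamma^n\to\frac1\Delta .
\end{equation}
Thus $\lambda_N\to1-4k/(3\Delta^2)\geq1/3$. Integrating the Hessian bound along line segments shows that $U$ is $(\gamma,\lambda_N)$-decay-convex for all large $N$.

\emph{Step 4: the memory.} Let $u^\T$ be a row of $M$ and let $1\leq n\leq N$. Put
\[
F(z)\coloneqq\E[\langle u,\phi_n\rangle\,|\,z],\qquad\tilde F(z)\coloneqq\E[\langle u,\phi_{-n}\rangle\,|\,z].
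\]
Then $\nabla_{z_m}F=\sqrt\tau B^{1/2}C_{mn}u$ and $\nabla_{z_m}\tilde F=\sqrt\tau B^{1/2}C_{m,-n}u$. By \eqref{eq:cl} and $c_l=c_{-l}$, each of $\|\nabla F\|_\gamma^2$ and $\|\nabla\tilde F\|_{1/\gamma}^2$ is at most $k\|u\|^2\gamma^n\,\tau\sum_l\gamma^lc_l^2$. The law of total covariance and Lemma \ref{lem:cov} give
\begin{align*}
\Cov_{\pi_{\theta,y}}\big(\langle u,\phi_n\rangle,\langle u,\phi_{-n}\rangle\big)
&=\E\langle u,C_{n,-n}(z)u\rangle+\Cov(F(z),\tilde F(z))\\
&\leq\|u\|^2\Big(c_{2n}+\frac{k\gamma^n}{\lambda_N}\,\tau\sum_{l\in\mathbb{Z}}\gamma^lc_l^2\Big).
\end{align*}
Multiply by $\tau$, sum over $n$ and over the rows of $M$, and use \eqref{eq:limits}. For every $T$,
\[
\limsup_{N\to\infty}\mathcal{M}_{T,N}(M)\leq\Big(\frac1{4\Delta^2}+\frac{k}{\Delta^4}\Big)\tr M^\T M .
\]
By \eqref{eq:trM} and Proposition \ref{prop:memory}, this is \eqref{eq:gap_bound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chi}]
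Let $M$ have only the rows $\sqrt{J_{ij}}(e_i+e_j)^\T$, $i\in A$, $j\notin A$. Since $K=0$, it separates $A$, and $\pi_{\theta,y}$ is itself of the form \eqref{eq:ferropath}, with $W=V_0+\frac\theta2\|Mx\|^2$. The entries of $M$ are nonnegative, so Lemma \ref{lem:domination} and the continuity of $G$ give
\[
\limsup_{N\to\infty}\mathcal{M}_{T,N}(M)\leq\int_0^T\tr\{MG(2t)M^\T\}\,\dd t\leq\frac14\tr\{M\chi M^\T\}.
\]
The right hand side is the claimed bound, and Proposition \ref{prop:memory} applies.
\end{proof}

\section{Proofs for section \ref{sec:discussion}}\label{app:discussion}

\begin{proof}[Proof of Lemma \ref{lem:verify}]
For a unit vector $v$, let $X$ be multiplication by $\langle v,x\rangle$, and let $\nu$ be the spectral measure of $H_0-E_0$ in the vector $X\psi_0$. By uniqueness $\psi_0$ is even, so $X\psi_0$ is orthogonal to $\psi_0$ and $\nu$ is carried by $[\Delta,\infty)$. Its first moment is $\frac12\langle\psi_0,[X,[H_0,X]]\psi_0\rangle$. This equals $1/2$ for oscillators. For spins it equals $2\sum_iv_i^2\Gamma_i\langle\psi_0,\sigma_i\psi_0\rangle\leq1/2$. Hence
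\[
0\leq\langle v,G(t)v\rangle=\int e^{-s|t|}\nu(\dd s)\leq\frac{e^{-\Delta|t|}}{\Delta}\int s\,\nu(\dd s)\leq\frac{e^{-\Delta|t|}}{2\Delta}.
\]
As $G(t)$ is symmetric, this proves a). By Lemma \ref{lem:domination}, decreasing $J$ cannot increase the nonnegative entries of $G(t)$, and so cannot increase its norm. This proves b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:longrange}]
Since $\alpha>D$, there is an integer $R$, depending only on $D$, $\alpha$ and $\kappa/\Delta^2$, such that $\kappa\sum_{j\in\mathbb{Z}^D,\|j\|>R}\|j\|^{-\alpha}\leq\Delta^2/8$. Write $J=J'+K'$, where $J'$ keeps the entries with $\|i-j\|\leq R$. Replacing $(J,0)$ by $(J',K')$ does not change $H$. Lemma \ref{lem:verify} gives Condition \ref{cond:decay} for $J'$, and $\|K'\|\leq\Delta^2/8$ because $K'$ is symmetric and its row sums obey this bound.

For each integer $m\geq1$, at most $2D\ell^{D-1}$ sites of the cube lie at distance $m$ from its complement. Thus $J'(A)\leq C\kappa R\,\ell^{D-1}$, where from now on $C$ depends only on $D$ and $\alpha$. The trace norm of a matrix is at most the sum of the Euclidean norms of its rows, so
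\[
\|K'_A\|_{\tr}\leq2D\ell^{D-1}\sum_{m\geq1}\Big(\sum_{j\in\mathbb{Z}^D,\,\|j\|\geq m}\kappa^2\|j\|^{-2\alpha}\Big)^{1/2}\leq C\kappa\,\ell^{D-1}\sum_{m\geq1}m^{D/2-\alpha}.
\]
The last series converges because $\alpha>1+D/2$. Now apply Theorem \ref{thm:gap}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:critical}]
Let $\chi^L$ be the matrix $\chi$ for the torus of even side $L$, and let $\hat\chi^L(p)$ be its eigenvalue on the plane wave of momentum $p$. We use the infrared bound at zero temperature and zero frequency \cite{dls,dlp,bjornberg}, which in our normalization states that
\begin{equation}\label{eq:infrared}
\hat\chi^L(p)\leq\frac{1}{2\kappa\,\varepsilon(p)},\qquad p\neq0 .
\end{equation}
Suppose first that $\kappa<\kappa_c$. By the definition of $\kappa_c$ and both parts of Lemma \ref{lem:verify}, Condition \ref{cond:decay} holds at coupling $\kappa$, with a fixed $\Delta>0$, along a sequence of tori with $L\to\infty$. On these tori $\hat\chi^L(p)\leq\Delta^{-2}$ for all $p$.

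For large $L$, the model on $\Lambda$ is obtained from the one on the torus by deleting couplings and discarding the decoupled sites. Lemma \ref{lem:domination} then gives $\chi_{ij}\leq\chi^L_{ij}$ for $i,j\in\Lambda$. For neighbours $i,j$, the symmetry of the torus under permutations of the coordinates gives
\[
\chi^L_{ii}+2\chi^L_{ij}+\chi^L_{jj}=\frac1{L^D}\sum_p\Big(4-\frac{2\varepsilon(p)}{D}\Big)\hat\chi^L(p).
\]
The factor in brackets is nonnegative, and the term $p=0$ is at most $4L^{-D}\Delta^{-2}$. Apply \eqref{eq:infrared} to the other terms and let $L\to\infty$. This yields
\[
\kappa(\chi_{ii}+2\chi_{ij}+\chi_{jj})\leq2I_D-\frac1D,
\]
and Theorem \ref{thm:chi} gives the claim for $\kappa<\kappa_c$.

For fixed finite $\Lambda$, the ground state belongs to a simple isolated eigenvalue, so it is $L^2$-continuous in $\kappa$. Lower semicontinuity of the trace norm extends the bound to $\kappa=\kappa_c$. The statement for $D=2$ made after the corollary follows from the same argument, using $\hat\chi^L(p)\leq\min\{\Delta^{-2},(2\kappa\varepsilon(p))^{-1}\}$.
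\end{proof}

\end{document}
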